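\documentclass[11pt]{article}
\usepackage{fullpage,amsfonts,amssymb,amsmath,amsthm}
\usepackage[breaklinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\BC}{\{0,1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}

\title{Exponential gap between cover/partition complexity and multiparty communication complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
For two players, the communication complexity of a total function is at most quadratic in the logarithm of its cover number or its partition number, and the exponent 2 is known to be optimal. We prove that in the number-on-forehead model both gaps are exponential, already for three players:
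\begin{itemize}
\item
There is an explicit total function on $n$-bit inputs whose nondeterministic and co-nondeterministic complexities are both $O(\log n)$ and whose randomized complexity is $\Omega(n^{1/11})$. A polynomial lower bound holds for up to $\frac{1}{25}\log n$ players. Thus $\mathsf{P}\neq\mathsf{NP}\cap\mathsf{coNP}$ in this model, and $\mathsf{NP}\cap\mathsf{coNP}$ is not even contained in $\mathsf{BPP}$.
\item
There are total three-player functions with $D(f)=\Omega(\chi(f))$, where $D(f)$ is the deterministic complexity and $\chi(f)$ is the partition number. This matches the trivial bound $D(f)\leq 3\chi(f)$. For randomized protocols we obtain $\tilde\Omega(\sqrt{\chi(f)})$.
\end{itemize}
The functions in the second result have very long inputs, so only the first result separates complexity classes.
\end{abstract}

\section{Introduction}

A deterministic protocol that communicates $c$ bits splits the inputs into at most $2^c$ pieces of a simple shape, and the function is constant on each piece. This gives two basic lower bounds. The \emph{partition number} $\chi(f)$ is the least number of such pieces in a partition of the inputs. The \emph{cover number} $\Cov(f)$ is the least number that suffices to cover each of $f^{-1}(0)$ and $f^{-1}(1)$ when overlaps are allowed. The deterministic complexity satisfies $D(f)\geq\log\chi(f)\geq\log\Cov(f)$.

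How much can these bounds lose?

For two players the pieces are rectangles, and the answer is known. Aho, Ullman and Yannakakis \cite{AUY} proved that $D(f)=O(\log^2\Cov(f))$ for every total function; in particular, $\mathsf{P}=\mathsf{NP}\cap\mathsf{coNP}$ in two-party communication. G\"o\"os, Pitassi and Watson \cite{GPW} found functions with $D(f)=\tilde\Omega(\log^{1.5}\chi(f))$. Ambainis and Kokainis \cite{AK} raised the exponent to $2-o(1)$, and their result was extended to randomized algorithms and protocols in \cite{AKK,Anshu}. For partitions of $f^{-1}(1)$ alone, Pabbaraju \cite{Pab} has determined the gap up to a constant factor.

We consider the same question in the \emph{number-on-forehead} model of Chandra, Furst and Lipton \cite{CFL}, which is closely tied to circuit lower bounds \cite{BNS,HG}. Here each of $k$ players sees all inputs except her own, and the pieces are cylinder intersections. The protocol of \cite{AUY} rests on the fact that two disjoint rectangles have disjoint rows or disjoint columns. Cylinder intersections have no such property.

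Several exponential separations are known in this model. Randomized protocols can be much cheaper than nondeterministic ones \cite{BDPW,KLM}. Nondeterministic protocols can be much cheaper than randomized ones \cite{LS,CA,DPV,She14} and than co-nondeterministic ones \cite{GS}. None of these results gives a hard function with small covers on \emph{both} sides. To our knowledge, it was open whether the bound of \cite{AUY} extends to three players, with exponent 2 or with any other exponent.

We show that it does not. Theorem \ref{th:main} gives an explicit total function with $\log\Cov(f)=O(\log n)$ and randomized complexity $n^{\Omega(1)}$. Theorems \ref{th:part} and \ref{th:partrand} give an exponential gap for the partition number as well, although on much longer inputs.

All our functions start from one observation. Write the input as $(x,y,z)$. The player who sees $x$ and $y$ can check that a promise holds \emph{for every possible $z$}. This makes a partial function total, and she still does not know which instance has to be solved. In the main construction, $x$ and $y$ share a polynomial $L$, stored under $K$ ``locks''. The promise is that at every point $z$ an odd number of locks are open, and that each open lock reveals $L(z)$. A nondeterministic protocol guesses an open lock. For the lower bound, we extrapolate from odd numbers of open locks to zero open locks.

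The main difficulty is that a lower bound above $\log n$ needs superpolynomially many points $z$. The instances at different points are then heavily correlated, and the players could try to recover $L(z)$ from points where many locks are open. Our key step is an algebraic lemma (Lemma \ref{lem:alg}) that rules out every cheap way of doing so.

The surrounding tools are known. We use the Cauchy--Schwarz argument of Babai, Nisan and Szegedy \cite{BNS}, a variant of Sherstov's pattern matrices \cite{She11}, generalized discrepancy as in \cite{LS,CA}, and a dual polynomial of the kind constructed by \v{S}palek \cite{Spa}. A lock is a form of conditional disclosure of a secret \cite{GIKM}. Extrapolating in the number of solutions of a total search problem is related to the arguments in \cite{GP,GHJ}. Lemma \ref{lem:alg} begins with the error-locator idea from BCH decoding \cite{Mas}, and is similar in spirit to the analysis of low-rank solutions of quadratic equations by Khot and Saket \cite{KS}.

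\section{Preliminaries}

Logarithms are binary, $[n]=\{1,\ldots,n\}$, and $\tilde\Omega$ hides factors that are polylogarithmic in its argument. The Hamming weight of a string $\sigma$ is $|\sigma|$.

\subsection{Complexity measures for multiparty communication}

Let $f:X_1\times\cdots\times X_k\to\BC$ be a total function. Player $i$ sees every argument except the $i$th.

\smallskip
{\bf Protocols.}
A deterministic protocol is a binary tree whose leaves are labelled by outputs. Each internal node belongs to a player, who chooses a child as a function of what she sees. The cost is the depth of the tree, and $D(f)$ is the least cost of a protocol for $f$. A randomized protocol is a distribution over deterministic ones. We write $R(f)$ for the least cost of a randomized protocol that errs with probability at most $1/3$ on every input.

{\bf Covers and partitions.}
A \emph{cylinder intersection} is a set with indicator function $g_1g_2\cdots g_k$, where $g_i$ is $\BC$-valued and does not depend on the $i$th argument. The inputs reaching a given leaf of a protocol form such a set. We let $\Cov(f)$ be the least $M$ such that each of $f^{-1}(0)$ and $f^{-1}(1)$ is a union of at most $M$ cylinder intersections. Thus $\log\Cov(f)$ is the larger of the nondeterministic and co-nondeterministic complexities of $f$. We let $\chi(f)$ be the least number of parts in a partition of all inputs into cylinder intersections on which $f$ is constant.

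Given a cover of $f^{-1}(1)$, each player can announce the values of all her functions $g_i$. Hence $D(f)\leq k\Cov(f)\leq k\chi(f)$.

{\bf Classes.}
For functions of $k$ arguments with $n$ bits each, the classes $\mathsf{P}^{cc}_k$, $\mathsf{BPP}^{cc}_k$ and $\mathsf{NP}^{cc}_k\cap\mathsf{coNP}^{cc}_k$ consist of the families for which $D(f)$, $R(f)$ and $\log\Cov(f)$, respectively, are polylogarithmic in $n$.

\subsection{Technical lemmas}

The first lemma, due to \cite{BNS}, removes players from a correlation bound.

\begin{lemma}\label{lem:cs}
Let $Z$ be a finite set and $G:Z^\ell\to\mathbb{R}$, with $\ell\geq1$. Let $g_1,\ldots,g_\ell:Z^\ell\to\BC$, where $g_j$ does not depend on the $j$th argument. Then
\[
\Bigl|\E\bigl[G\,g_1\cdots g_\ell\bigr]\Bigr|^{2^\ell}\leq \E_{z^0,z^1\in Z^\ell}\ \prod_{\omega\in\BC^\ell}G(z_1^{\omega_1},\ldots,z_\ell^{\omega_\ell}).
\]
\end{lemma}
\begin{proof}
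See Appendix \ref{app:tech}.
\end{proof}

Next we describe how data is split between two inputs. For a finite vector space $V$ over $\F_2$, put $\widehat V=\F_2\times V\times V$. The triple $(p,v^0,v^1)\in\widehat V$ \emph{encodes} $v^p$. We call $p$ the \emph{selector} and $v^0,v^1$ the \emph{slots}. An element of $\widehat V^M$ encodes an element of $V^M$ block by block.

A \emph{random sharing} of $v\in V^M$ is a pair $(x,y)$ in which $y\in\widehat V^M$ is uniform and $x+y$ is an independent, uniformly random encoding of $v$. For a linear functional $\lambda:V^M\to\F_2$, let $|\lambda|$ be the number of blocks on which $\lambda$ is nonzero.

\begin{lemma}\label{lem:share}
For all $\alpha,\beta:\widehat V^M\to\BC$ there are real numbers $a_\lambda$ with $\sum_\lambda|a_\lambda|\leq1$ such that, for every $v\in V^M$, a random sharing $(x,y)$ of $v$ satisfies
\[
\E[\alpha(x)\beta(y)]=\sum_\lambda a_\lambda\,2^{-|\lambda|}(-1)^{\lambda(v)}.
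\]
The sum is over all linear functionals $\lambda:V^M\to\F_2$.
\end{lemma}
\begin{proof}
See Appendix \ref{app:tech}.
\end{proof}

The third lemma recovers the value of a low-degree polynomial at the origin from its values on strings of odd weight.

\begin{lemma}\label{lem:dual}
Let $d\geq1$, let $A\geq4$ be even, and let $K=Ad^2+1$. There is a function $\psi:\BC^K\to\mathbb{R}$ that depends only on the weight, vanishes on even weights, and has the following properties.
\begin{enumerate}
\item $\sum_\sigma\psi(\sigma)h(\sigma)=h(0^K)$ for every real polynomial $h$ of degree at most $d$.
\item The number $\psi_0=\sum_{|\sigma|=1}\psi(\sigma)$ lies in $[1,1.6]$, and $\sum_{|\sigma|>1}|\psi(\sigma)|\leq 3.3\,\psi_0/A$.
\end{enumerate}
In particular, $\sum_\sigma\psi(\sigma)=1$ and $\sum_\sigma|\psi(\sigma)|\leq3$.
\end{lemma}
\begin{proof}
See Appendix \ref{app:tech}.
\end{proof}

\subsection{Finite fields}

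Let $\F=\F_{2^m}$. The trace $\Tr(a)=\sum_{i=0}^{m-1}a^{2^i}$ is an $\F_2$-linear map from $\F$ onto $\F_2$. We use three standard facts.
\begin{enumerate}
\item[(F1)] Every $\F_2$-linear functional on an $\F$-vector space has the form $\Tr\circ\Lambda$ with $\Lambda$ an $\F$-linear functional. In a finite space, the average of $(-1)^{\Tr\Lambda(\cdot)}$ is $1$ if $\Lambda=0$, and is $0$ otherwise.
\item[(F2)] There are $\beta_j,\beta_j^*\in\F$, $j\in[m]$, such that $a=\sum_j\beta_j\Tr(\beta_j^*a)$ for all $a\in\F$.
\item[(F3)] For every polynomial $P$ and every $i$, we have $P(\xi)^{2^i}=P_i(\xi^{2^i})$ for a polynomial $P_i$ of the same degree as $P$.
\end{enumerate}

\section{Results}\label{sec:res}

\begin{theorem}\label{th:main}
For all sufficiently large $n$ and all $3\leq k\leq\frac1{25}\log n$, there is a total function $f:(\BC^n)^k\to\BC$, computable in time polynomial in $n$, such that
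\[
\log\Cov(f)=O(\log n)\qquad\text{and}\qquad R(f)=\Omega\bigl(n^{1/11}/4^k\bigr).
\]
\end{theorem}

\begin{proof}
We define the function and derive the theorem from four lemmas, which are proved in Section \ref{sec:key} and Appendix \ref{app:main}. Fix an integer $d\geq1$ and set
\[
q=2^{k-2},\qquad K=4d^2+1,\qquad T=(q+1)(d+1),\qquad m=(K+3)q+d,\qquad \F=\F_{2^m}.
\]
We work with four spaces of functions $\F\to\F$, written in a variable $\xi$:
\begin{align*}
\cP&=\{\text{polynomial functions of degree at most }T\},\\
\cS&=\{\Tr\circ P: P\in\cP\},\\
\cJ&=\operatorname{span}_\F\bigl\{\xi^a(\xi^{2^i})^b:\ 0\leq a,b\leq2T,\ 0\leq i<m\bigr\},\\
\cC&=\operatorname{span}_\F\bigl\{\xi^a(\xi^{2^i})^b(\xi^{2^j})^c:\ 0\leq a,b,c\leq2T,\ 0\leq i,j<m\bigr\}.
\end{align*}
The space $\cS$ is an $\F_2$-space of $\BC$-valued functions and contains the constant $1$. We have $\cP\subseteq\cJ\subseteq\cC$, and $sJ\in\cC$ whenever $s\in\cS$ and $J\in\cJ$. Two expressions that define the same function are the same element of these spaces. Let $V=\cS\times\cC$, viewed as a vector space over $\F_2$.

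\begin{definition}\label{def:f}
A tuple $v=((s_1,c_1),\ldots,(s_K,c_K))\in V^K$ is \emph{legal} if $s_1+\cdots+s_K=1$ and there exist $L\in\cP$ and $J_1,\ldots,J_K\in\cJ$ with
\[
c_i=L+(1+s_i)J_i\qquad\text{for all }i\in[K].
\]
The function $f_{d,k}$ has arguments $x,y\in\widehat V^K$ and $z_1,\ldots,z_{k-2}\in\F$. Write $z=z_1+\cdots+z_{k-2}$. If $x+y$ encodes a legal tuple, the value of $f_{d,k}$ is $\Tr L(z)$. Otherwise the value is $0$.
\end{definition}

We say that lock $i$ is \emph{open} at $\xi$ if $s_i(\xi)=1$. In a legal tuple, an odd number of locks are open at each point, and every open lock satisfies $c_i(\xi)=L(\xi)$. So $L$ is determined by $v$, and $f_{d,k}$ is well defined. The same fact gives small covers.

\begin{lemma}\label{lem:cover}
We have $\Cov(f_{d,k})\leq16K+1$. Each argument of $f_{d,k}$ can be written with $O(d^{11}q^6)$ bits, and $f_{d,k}$ is computable in time polynomial in $d$ and $q$.
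\end{lemma}
\begin{proof}
See Appendix \ref{app:main}.
\end{proof}

For the lower bound we need to know which linear functionals of $c_i$ can avoid the mask $(1+s_i)J_i$. Given an $\F$-linear functional $\Lambda:\cC\to\F$, define the $\F_2$-space
\[
N(\Lambda)=\{u\in\cS:\ \Lambda(uJ)=0\text{ for all }J\in\cJ\},
\]
and let $r(\Lambda)$ be its codimension in $\cS$. The functional avoids the mask exactly when $1+s_i\in N(\Lambda)$, which is unlikely if $r(\Lambda)$ is large. The next lemma deals with small $r(\Lambda)$. It says that if $\Lambda$ can avoid the mask while the lock is closed at $\zeta$, then $\Lambda$ is blind to the point $\zeta$.

\begin{lemma}\label{lem:alg}
Suppose that $r(\Lambda)\leq T$ and that some $u\in N(\Lambda)$ has $u(\zeta)=1$. Then there is a polynomial $h$ over $\F$ with $\deg h\leq r(\Lambda)$ and $h(\zeta)\neq0$ such that $\Lambda(hP)=0$ for all polynomials $P$ of degree at most $2T$.
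\end{lemma}
\begin{proof}
See Section \ref{sec:key}.
\end{proof}

A \emph{random legal tuple} is generated as follows. Choose $(s_1,\ldots,s_K)\in\cS^K$ uniformly subject to $\sum_is_i=1$. Independently, choose $L\in\cP$ and $J_1,\ldots,J_K\in\cJ$ uniformly, and define the $c_i$ as in Definition \ref{def:f}. We write $s(\xi)=(s_1(\xi),\ldots,s_K(\xi))$.

By interpolation, a uniform element of $\cS$ takes independent uniform values at any $q\leq T+1$ distinct points. Therefore, for distinct $\zeta_1,\ldots,\zeta_q$,
\begin{equation}\label{eq:indep}
s(\zeta_1),\ldots,s(\zeta_q)\ \text{ are independent and uniform over the odd-weight strings in }\BC^K.
\end{equation}
Take $\psi$ from Lemma \ref{lem:dual} with $A=4$, and put $\varphi=2^{K-1}\psi$. For a uniform odd-weight string $\sigma$ and every polynomial $h$ of degree at most $d$, we have
\begin{equation}\label{eq:phi}
\E[\varphi(\sigma)h(\sigma)]=h(0^K),\qquad \E|\varphi(\sigma)|\leq3,\qquad \max|\varphi|\leq2^{K+1}.
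\end{equation}
Weighting by $\varphi(s(\zeta))$ thus makes low-degree tests behave as if every lock were closed at $\zeta$. Define
\[
\Psi(v,\zeta)=\varphi(s(\zeta))\,(-1)^{\Tr L(\zeta)}.
\]

\begin{lemma}\label{lem:fourier}
Let $\zeta_1,\ldots,\zeta_q\in\F$ be distinct and let $\lambda:V^K\to\F_2$ be linear. For a random legal tuple $v$,
\[
2^{-|\lambda|}\,\Bigl|\E\Bigl[(-1)^{\lambda(v)}\prod_{a=1}^q\Psi(v,\zeta_a)\Bigr]\Bigr|\leq3^q\,2^{-d}.
\]
\end{lemma}
\begin{proof}
See Section \ref{sec:key}.
\end{proof}

Now let $v$ be a random legal tuple, let $(x,y)$ be a random sharing of $v$, and let $z_1,\ldots,z_{k-2}$ be independent and uniform. Lemmas \ref{lem:cs}, \ref{lem:share} and \ref{lem:fourier} together give the following bound.

\begin{lemma}\label{lem:disc}
If $g$ is the indicator function of a cylinder intersection, then
\[
\bigl|\E[\Psi(v,z)\,g(x,y,z_1,\ldots,z_{k-2})]\bigr|\leq4\cdot2^{-d/q}.
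\]
\end{lemma}
\begin{proof}
See Appendix \ref{app:main}.
\end{proof}

Suppose that a randomized protocol $\Pi$ of cost $c$ computes $f_{d,k}$ with error at most $1/12$. For each input, the average of $(-1)^{\Tr L(z)+\Pi}$ over the coins lies in $[5/6,1]$. By \eqref{eq:indep} and \eqref{eq:phi},
\[
\E\bigl[\Psi(v,z)(-1)^{\Pi}\bigr]\geq\E\varphi(s(z))-\tfrac16\E|\varphi(s(z))|\geq\tfrac12 .
\]
For each setting of the coins, $(-1)^\Pi$ is a signed sum of at most $2^c$ indicators of cylinder intersections. So Lemma \ref{lem:disc} bounds the left-hand side by $2^{c+2-d/q}$, and $c\geq d/q-3$. Reducing the error from $1/3$ to $1/12$ costs a constant factor, so $R(f_{d,k})=\Omega(d/q-3)$.

Given $n$ and $k$, choose $d=\Theta((n/q^6)^{1/11})$ so that the arguments fit into $n$ bits, and pad them with dummy bits. Then $d/q=\Omega(n^{1/11}/4^k)$, which tends to infinity in the stated range of $k$. Also $\Cov(f_{d,k})=O(d^2)=O(n)$.
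\end{proof}

\begin{corollary}
For every $k=k(n)$ with $3\leq k\leq\frac1{25}\log n$, we have $\mathsf{NP}^{cc}_k\cap\mathsf{coNP}^{cc}_k\not\subseteq\mathsf{BPP}^{cc}_k$. In particular, $\mathsf{P}^{cc}_k\neq\mathsf{NP}^{cc}_k\cap\mathsf{coNP}^{cc}_k$.
\end{corollary}

{\bf Implications for partitions.}
The covers in Lemma \ref{lem:cover} overlap, because several locks can be open at once. To obtain a partition, we let the third player check that every instance has exactly one solution. A discrepancy argument can then no longer work directly, since a function with a small partition is itself a short sum of cylinder intersections. We remove the third player in a different way, by fixing her entire strategy. This requires many more instances, and hence much longer inputs.

\begin{theorem}\label{th:part}
For every $K$ there is a total three-player function $f$ with $\chi(f)\leq2K+1$ and $D(f)\geq K\log(3/2)$.
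\end{theorem}

\begin{theorem}\label{th:partrand}
For infinitely many $n$ there is a total function $f:(\BC^n)^3\to\BC$ with $\chi(f)=O(\log^2n)$ and $R(f)=\tilde\Omega(\log n)$. In particular, $R(f)=\tilde\Omega(\sqrt{\chi(f)})$.
\end{theorem}

\begin{proof}[Proofs]
See Appendix \ref{app:part}.
\end{proof}

Since $D(f)\leq3\chi(f)$, Theorem \ref{th:part} determines the largest possible gap up to a constant factor. The best general upper bound on $D(f)$ is $\Theta(\chi(f))$ for three players, whereas for two players it is $\log^{2\pm o(1)}\chi(f)$.

\subsection{Proofs of Lemmas \ref{lem:alg} and \ref{lem:fourier}}\label{sec:key}

\begin{proof}[Proof of Lemma \ref{lem:alg}]
Extend $\Lambda$ to an $\F$-linear functional on all functions $\F\to\F$. Write $N=N(\Lambda)$ and $r=r(\Lambda)$. Let $\overline N$ and $\overline\cS$ be the $\F$-spans of $N$ and $\cS$.

\textbf{A polynomial in $\overline N$.}
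The codimension of $\overline N$ in $\overline\cS$ is at most $r$. By (F2), $\overline\cS$ contains all polynomial functions of degree at most $r\leq T$. Polynomials of degree at most $r$ form a space of dimension $r+1$. Hence there is a nonzero polynomial $g$ with $\deg g\leq r$ and $g(\xi)\in\overline N$.

The functions in $N$ are $\BC$-valued, so $(\sum_ja_ju_j)^2=\sum_ja_j^2u_j$ for $a_j\in\F$ and $u_j\in N$. This shows that $\overline N$ is closed under squaring. Therefore
\begin{equation}\label{eq:conj}
\Lambda\bigl(g(\xi)^{2^i}J(\xi)\bigr)=0\qquad\text{for all }i\geq0\text{ and all }J\in\cJ.
\end{equation}

\textbf{The choice of $h$.}
Call a nonzero polynomial $h$ an \emph{annihilator} if $\Lambda(hP)=0$ whenever $\deg P\leq2T$. By \eqref{eq:conj}, $g$ is an annihilator. Let $h$ be an annihilator of least degree, so that $\deg h\leq\deg g\leq r$. It remains to show that $h(\zeta)\neq0$.

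Suppose instead that $h(X)=(X-\zeta)h'(X)$. We will prove that $\Lambda(h')=0$. Every $P$ of degree at most $2T$ can be written as $P(\zeta)+(X-\zeta)P'$ with $\deg P'<2T$, and then $\Lambda(h'P)=P(\zeta)\Lambda(h')+\Lambda(hP')=0$. So $h'$ will be an annihilator of smaller degree, which is a contradiction.

\textbf{Passing through the powers $\xi^{2^i}$.}
We claim that for every $0\leq i<m$ and every polynomial $W$ of degree at most $2T$,
\begin{equation}\label{eq:chain}
\Lambda\Bigl(h'(\xi)\,(\xi-\zeta)^{2^i}\,W(\xi^{2^i})\Bigr)=0.
\end{equation}
For $i=0$, this says that $h$ is an annihilator. Let $i\geq1$ and assume the claim for $i-1$. By (F3), $g(\xi)^{2^i}=g_i(\xi^{2^i})$, where $1\leq\deg g_i=\deg g\leq T$. Divide with remainder:
\[
W=g_iW_1+W_2,\qquad \deg W_1\leq2T-1,\qquad\deg W_2\leq T-1.
\]
The contribution of $g_iW_1$ to \eqref{eq:chain} is $\Lambda(g(\xi)^{2^i}J(\xi))$, where
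\[
J(\xi)=h'(\xi)\,\bigl(\xi^{2^i}-\zeta^{2^i}\bigr)\,W_1(\xi^{2^i})\in\cJ.
\]
This contribution is zero by \eqref{eq:conj}. For the remainder, put $W_3(X)=(X-\zeta^{2^{i-1}})W_2(X^2)$. Then $\deg W_3\leq2T$ and
\[
(\xi-\zeta)^{2^i}W_2(\xi^{2^i})=(\xi-\zeta)^{2^{i-1}}W_3(\xi^{2^{i-1}}).
\]
So the contribution of $W_2$ is zero by the induction hypothesis. This proves \eqref{eq:chain}.

\textbf{Using $u$.}
Write $u=\Tr\circ U$ with $\deg U\leq T$, and let $U(X)-U(\zeta)=(X-\zeta)U'(X)$. Since $u(\zeta)=1$,
\[
u(\xi)-1=\sum_{i=0}^{m-1}(\xi-\zeta)^{2^i}U'(\xi)^{2^i}.
\]
By (F3) and \eqref{eq:chain}, $\Lambda(h'(u-1))=0$. We also have $\Lambda(h'u)=0$, because $u\in N$ and $h'\in\cJ$. Subtracting gives $\Lambda(h')=0$, as required.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:fourier}]
Let $I\subseteq[K]$ be the set of blocks on which $\lambda$ is nonzero, and let $\Gamma$ be the expectation in the statement. By \eqref{eq:indep} and \eqref{eq:phi}, $|\Gamma|\leq3^q$. This proves the lemma when $|I|>d$. From now on we assume that $|I|\leq d$, and we show that $|\Gamma|\leq3^q2^{-d}$.

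\textbf{Averaging over the masks and over $L$.}
By (F1),
\[
\lambda(v)=\sum_{i\in I}\bigl(\mu_i(s_i)+\Tr\Lambda_i(c_i)\bigr),
\]
where $\mu_i:\cS\to\F_2$ is $\F_2$-linear and $\Lambda_i:\cC\to\F$ is $\F$-linear. Put $N_i=N(\Lambda_i)$ and $r_i=r(\Lambda_i)$. Substitute $c_i=L+(1+s_i)J_i$. Averaging over $J_i$ produces the indicator of the event $1+s_i\in N_i$. Averaging over $L$ gives $\Gamma=0$ unless
\begin{equation}\label{eq:reads}
\sum_{i\in I}\Lambda_i(L)=\sum_{a=1}^qL(\zeta_a)\qquad\text{for all }L\in\cP.
\end{equation}
So we may assume \eqref{eq:reads}, and then
\[
\Gamma=\E\Bigl[\prod_{a=1}^q\varphi(s(\zeta_a))\prod_{i\in I}(-1)^{\mu_i(s_i)}\,\mathbf{1}[1+s_i\in N_i]\Bigr].
\]

\textbf{Conditioning on the evaluations.}
Let $\sigma^a=s(\zeta_a)$. Since $|I|<K$, there is an index $i_0\notin I$. The functions $s_i$ with $i\neq i_0$ are independent and uniform in $\cS$, and their values at the points $\zeta_a$ determine the values of $s_{i_0}$ there. Hence, given $\sigma^1,\ldots,\sigma^q$, the functions $s_i$ with $i\in I$ are still independent, and each is uniform subject to its own $q$ values. It follows that
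\begin{equation}\label{eq:gamma}
\Gamma=\E\Bigl[\prod_{a=1}^q\varphi(\sigma^a)\prod_{i\in I}\gamma_i(\sigma^1_i,\ldots,\sigma^q_i)\Bigr],
\end{equation}
where, for $b\in\BC^q$ and a uniform $t\in\cS$,
\[
\gamma_i(b)=\E\bigl[(-1)^{\mu_i(t)}\,\mathbf{1}[1+t\in N_i]\ \bigm|\ t(\zeta_a)=b_a\text{ for all }a\bigr].
\]
The event $1+t\in N_i$ has probability $2^{-r_i}$, and the conditioning event has probability $2^{-q}$. Thus $|\gamma_i(b)|\leq2^{q-r_i}$.

\textbf{Large total codimension.}
If $\sum_{i\in I}r_i>(q+1)d$, then $\prod_{i\in I}|\gamma_i|\leq2^{qd-(q+1)d}=2^{-d}$. By \eqref{eq:gamma}, $|\Gamma|\leq3^q2^{-d}$.

\textbf{Small total codimension.}
Now suppose that $\sum_{i\in I}r_i\leq(q+1)d$. We claim that for some $i\in I$, every $u\in N_i$ has $u(\zeta_1)=0$. If not, then Lemma \ref{lem:alg} applies to every $\Lambda_i$ at the point $\zeta_1$ and gives polynomials $h_i$. Consider
\[
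L(X)=\prod_{i\in I}h_i(X)\prod_{a=2}^q(X-\zeta_a).
\]
Its degree is at most $(q+1)d+q-1\leq T$, so $L\in\cP$. It is a multiple of each $h_i$, so the left-hand side of \eqref{eq:reads} is zero. The right-hand side is $L(\zeta_1)\neq0$. This contradiction proves the claim.

For the index $i$ given by the claim, $1+t\in N_i$ implies $t(\zeta_1)=1$. So $\gamma_i(b)=0$ whenever $b_1=0$. Fix $\sigma^2,\ldots,\sigma^q$ in \eqref{eq:gamma}. As a function of $\sigma^1\in\BC^K$, the product of the $\gamma_i$ depends on at most $d$ coordinates and vanishes at $0^K$. By \eqref{eq:indep} and \eqref{eq:phi}, its average against $\varphi(\sigma^1)$ is zero. Hence $\Gamma=0$.
\end{proof}

\section{Conclusions}

With two players, short certificates for both values of a total function always yield a short protocol. With three players they do not. We have given an explicit function whose certificates have $O(\log n)$ bits and whose randomized complexity is $n^{\Omega(1)}$. We have also shown that, in terms of the partition number alone, the trivial protocol is optimal up to a constant factor.

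Our results for partitions are weaker than those for covers in one important respect. The lower bound in Theorem \ref{th:partrand} is only about $\log n$, and the one in Theorem \ref{th:part} is far smaller as a function of $n$. We do not know a three-player function with $\log\chi(f)=O(\log n)$ and $D(f)=n^{\Omega(1)}$. A proof would have to use the tree structure of protocols, because every argument that uses only the partition into leaves is limited by $\log\chi(f)$.

We have not tried to optimize the exponent $1/11$. It would be interesting to know whether $\log\Cov(f)=O(\log n)$ is compatible with $D(f)=\Omega(n)$. Finally, Lemma \ref{lem:disc} is a generalized discrepancy bound, and Lee, Schechtman and Shraibman \cite{LSS} showed that such bounds carry over to quantum protocols in this model. So for fixed $k$, the function of Theorem \ref{th:main} is hard for those protocols as well.

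\appendix

\section{Proofs of technical lemmas}\label{app:tech}

\begin{proof}[Proof of Lemma \ref{lem:cs}]
We use induction on $\ell$. The function $g_\ell$ does not depend on $z_\ell$, so the Cauchy--Schwarz inequality gives
\[
\E[Gg_1\cdots g_\ell]^2\leq\E_{z_1,\ldots,z_{\ell-1}}\Bigl(\E_{z_\ell}Gg_1\cdots g_{\ell-1}\Bigr)^2=\E_{z_\ell^0,z_\ell^1}\ \E_{z_1,\ldots,z_{\ell-1}}\bigl[G'g_1'\cdots g_{\ell-1}'\bigr].
\]
Here $G'$ is the product of the two restrictions of $G$ to $z_\ell=z_\ell^0$ and $z_\ell=z_\ell^1$, and $g_j'$ is defined in the same way. For $\ell=1$ this is the claim. For $\ell>1$, raise both sides to the power $2^{\ell-1}$, use Jensen's inequality, and apply the induction hypothesis to $G'$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:share}]
Expand $\alpha$ and $\beta$ in the characters $\eta$ of $\widehat V^M$. For a fixed $w$,
\[
\E_y[\alpha(w+y)\beta(y)]=\sum_\eta\hat\alpha(\eta)\hat\beta(\eta)\eta(w).
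\]
By the Cauchy--Schwarz inequality and Parseval's identity, $\sum_\eta|\hat\alpha(\eta)\hat\beta(\eta)|\leq1$.

It remains to average $\eta(w)$ over the encodings $w$ of $v$. The blocks are independent. On one block, $\eta$ has the form $(-1)^{\varepsilon p+\lambda^0(v^0)+\lambda^1(v^1)}$. Its average over the encodings of $v_i$ is
\[
\frac12\sum_{p\in\BC}(-1)^{\varepsilon p+\lambda^p(v_i)}\,\mathbf{1}[\lambda^{1-p}=0].
\]
This is $0$ if both $\lambda^0$ and $\lambda^1$ are nonzero. It is $\pm\frac12(-1)^{\lambda^p(v_i)}$ if only $\lambda^p$ is nonzero, and it is the constant $0$ or $1$ if both are zero. So the average of $\eta$ is $\theta\,2^{-|\lambda|}(-1)^{\lambda(v)}$, where $\theta\in\{0,\pm1\}$ and $\lambda$ depend only on $\eta$. Collecting the terms with the same $\lambda$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:dual}]
For $0\leq j\leq d$, let
\[
t_j=1+Aj^2,\qquad \psi_j=\prod_{l\neq j}\frac{t_l}{t_l-t_j},
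\]
where $l$ ranges over $\{0,\ldots,d\}$. Spread the mass $\psi_j$ evenly over the strings of weight $t_j$, and set $\psi=0$ elsewhere. All $t_j$ are odd.

The average of a product of $e$ distinct variables over the strings of weight $t$ is $\binom te/\binom Ke$. So the average of $h$ over these strings is a polynomial in $t$ of degree at most $d$. Property 1 is Lagrange's formula for the value of this polynomial at $t=0$.

We have $\psi_0=\prod_{l=1}^d(1+\frac1{Al^2})$, which lies between $1$ and $e^{\pi^2/24}<1.6$. For $j\geq1$,
\[
|\psi_j|\leq\frac{\psi_0}{Aj^2}\prod_{\substack{1\leq l\leq d\\ l\neq j}}\frac{l^2}{|l^2-j^2|}=\frac{\psi_0}{Aj^2}\cdot\frac{2\,(d!)^2}{(d-j)!\,(d+j)!}\leq\frac{2\psi_0}{Aj^2}.
\]
Summing over $j$ gives property 2, since $\pi^2/3<3.3$.
\end{proof}

\section{Proofs of Lemmas \ref{lem:cover} and \ref{lem:disc}}\label{app:main}

\begin{proof}[Proof of Lemma \ref{lem:cover}]
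The player with $z_1$ on her forehead sees $x$ and $y$. So the inputs for which $x+y$ does not encode a legal tuple form one cylinder intersection, on which $f_{d,k}=0$.

Fix $b\in\BC$. For each $i\in[K]$ and all bits $p,p',a,a',e,e'$ with $a+a'=1$ and $e+e'=b$ in $\F_2$, consider the inputs that satisfy three conditions:
\begin{enumerate}
\item $x+y$ encodes a legal tuple;
\item block $i$ of $x$ has selector $p$, and its slot $p+p'$ holds a pair $(s,c)$ with $s(z)=a$ and $\Tr c(z)=e$;
\item block $i$ of $y$ has selector $p'$, and its slot $p+p'$ holds a pair $(s',c')$ with $s'(z)=a'$ and $\Tr c'(z)=e'$.
\end{enumerate}
These conditions do not depend on $z_1$, $y$ and $x$, respectively, so they define a cylinder intersection. On this set, $s_i(z)=1$ and $\Tr L(z)=\Tr c_i(z)=b$. Conversely, every legal input has an open lock at $z$. So these $16K$ sets cover all legal inputs with value $b$.

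The $\F_2$-dimension of $\cC$ is at most $m^3(2T+1)^3$, and $\cS\subseteq\cC$. Since $K=O(d^2)$, $m=O(d^2q)$ and $T=O(dq)$, an element of $\widehat V^K$ takes $O(Km^3T^3)=O(d^{11}q^6)$ bits. An element of $\F$ takes $m$ bits.

Reducing exponents by the rule $\xi^{2^m}=\xi$ gives a basis of monomials for $\cC$, and linear algebra gives a basis for $\cS$. Once the $s_i$ are known, legality is the solvability of a linear system in the coefficients of $L$ and of the $J_i$. Solving the system also gives $L$. All of this takes polynomial time.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:disc}]
Write $\vec z=(z_1,\ldots,z_{k-2})$ and
\[
g=\alpha(x,\vec z)\,\beta(y,\vec z)\,g_1\cdots g_{k-2},
\]
where $g_j$ does not depend on $z_j$. Fix $(v,x,y)$ and apply Lemma \ref{lem:cs} to $G(\vec z)=\Psi(v,z)\alpha(x,\vec z)\beta(y,\vec z)$. Averaging over $(v,x,y)$ and using Jensen's inequality, we get
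\[
\bigl|\E[\Psi(v,z)g]\bigr|^q\leq\E_{\vec z^{\,0},\vec z^{\,1}}\ \E_{v,x,y}\Bigl[\alpha'(x)\beta'(y)\prod_{\omega\in\BC^{k-2}}\Psi(v,\zeta_\omega)\Bigr].
\]
Here $\zeta_\omega=\sum_jz_j^{\omega_j}$, and $\alpha',\beta'$ are $\BC$-valued functions determined by $\vec z^{\,0}$ and $\vec z^{\,1}$.

Suppose that the $q$ points $\zeta_\omega$ are distinct. We average over the sharing using Lemma \ref{lem:share}, and then over $v$ using Lemma \ref{lem:fourier}. This bounds the inner expectation by $3^q2^{-d}$.

For $\omega\neq\omega'$, the difference $\zeta_\omega-\zeta_{\omega'}$ is uniform in $\F$. So the points fail to be distinct with probability at most $q^22^{-m}$. In that case the inner expectation is at most $2^{(K+1)q}$ by \eqref{eq:phi}. Since $m=(K+3)q+d$, the total is at most
\[
3^q2^{-d}+q^24^{-q}2^{-d}\leq4^q2^{-d}.
\]
Taking the $q$th root proves the lemma.
\end{proof}

\section{Proofs of Theorems \ref{th:part} and \ref{th:partrand}}\label{app:part}

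In both proofs, $x$ and $y$ are lists of $N$ two-party instances, and the third argument selects one of them. The third player sees only $(x,y)$. Her \emph{strategy} on $(x,y)$ is the list of her choices at all the nodes that belong to her. In a protocol of cost $c$, a strategy has fewer than $2^c$ bits. Once the strategy is fixed, the other two players can run the protocol on their own. Treating one player's messages as help for the others, and then using a direct product bound, goes back to \cite{BHK,BPSW}. Ramsey arguments have been used in this model since \cite{CFL}.

\begin{proof}[Proof of Theorem \ref{th:part}]
We use two published results.
\begin{itemize}
\item (Hales and Jewett \cite{HJ}.) For every finite set $\Sigma$ and every $r$, there is an $N$ such that every $r$-colouring of $\Sigma^N$ has a monochromatic line. A line is obtained by choosing a nonempty set of \emph{active} coordinates, fixing all other coordinates, and letting one common symbol of $\Sigma$ vary in the active coordinates.
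\item (Kaibel and Weltge \cite{KW}.) Suppose that a rectangle of pairs of subsets of $[K]$ contains no pair with exactly one common element. Then it contains at most $2^K$ disjoint pairs.
\end{itemize}

\textbf{The function.}
Let $\Sigma$ be the set of pairs $(u,v)$ of subsets of $[2K]$ with $|u\cap v|=1$. Take $N$ from the Hales--Jewett theorem for $r=2^{2^K}$. The arguments of $f$ are two lists $x,y$ of $N$ subsets of $[2K]$ and an index $j\in[N]$. Call $(x,y)$ legal if $(x_l,y_l)\in\Sigma$ for all $l\in[N]$. Set $f=1$ if $(x,y)$ is legal and the element of $x_j\cap y_j$ is at most $K$, and set $f=0$ otherwise.

The illegal inputs form one cylinder intersection. For each $i\in[2K]$, the legal inputs with $i\in x_j$ and $i\in y_j$ form another. These sets partition the inputs, and $f$ is constant on each. So $\chi(f)\leq2K+1$.

\textbf{The lower bound.}
Consider a protocol for $f$ of cost $c$. We may assume that $c\leq K$. Colour each legal pair $(x,y)\in\Sigma^N$ by the third player's strategy. Take a monochromatic line and an active coordinate $j$.

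Given sets $u$ and $v$, Alice and Bob put them into the active coordinates of the line. They run the protocol with this $j$ and with the strategy of the line. This is a two-party protocol of cost at most $c$. On every $(u,v)\in\Sigma$, it tells which half of $[2K]$ contains the common element.

Consider a leaf of this protocol with output $1$. Restrict its rectangle to any one of the $3^K$ disjoint pairs on the first half of $[2K]$. The resulting rectangle on the second half has no pair with exactly one common element, so it has at most $2^K$ disjoint pairs. Hence the leaf contains at most $6^K$ disjoint pairs. The same holds for a leaf with output $0$, with the two halves exchanged. Each of the $9^K$ disjoint pairs reaches some leaf, so $2^c\geq(3/2)^K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:partrand}]
Let $d$ be large. Set $A=2^{16}$, $K=Ad^2+1$, $t=2^d$ and $N=4t$.

\textbf{The function.}
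We use encodings with $V=\F_2$. The arguments $x,y$ lie in $(\widehat V^K)^N$, so $x+y$ encodes strings $\sigma^1,\ldots,\sigma^N\in\BC^K$. Call $(x,y)$ legal if all these strings have weight $1$. The third argument is a pair $(j,b)$ with $j\in[N]$ and $b\in[\lceil\log K\rceil]$. On legal inputs, $f$ is the $b$th bit of the position of the $1$ in $\sigma^j$, with positions numbered from $0$. On illegal inputs, $f=0$. The input length is $n=3KN=2^{\Theta(d)}$.

Classify the legal inputs by this position, by the two selectors of $x$ and $y$ at that position, by the two bits in the selected slots, and by the value of $f$. As in Lemma \ref{lem:cover}, each class is a cylinder intersection. The position is unique, so the classes are disjoint. Together with the illegal inputs they give $\chi(f)\leq16K+1=O(\log^2n)$.

By running an amplified protocol for each $b$, the players can find the whole position with probability at least $3/4$, at cost $c=O(R(f)\log K\log\log K)$. We show that $c\geq d/2-12$, which proves the theorem. We may assume that $c\leq d$, so a strategy has at most $t$ bits.

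\textbf{Removing the third player.}
Fix the coins so that the position is found with probability at least $3/4$ for a uniform legal pair $(x,y)$ and a uniform $j$. With probability at least $1/2$ over $(x,y)$, the protocol succeeds for at least half of all $j$. In that case, it succeeds on every element of a random $t$-subset of $[N]$ with probability at least $((N/2-t)/N)^t=4^{-t}$. A uniformly random strategy is the true one with probability at least $2^{-t}$.

By averaging, we can fix the subset, the strategy, and the instances outside the subset. This leaves a two-party protocol on $t$ instances. On uniform legal instances, it finds all $t$ positions with probability at least $\frac12\,8^{-t}\geq16^{-t}$. Let the two players verify each claimed position with four more bits, and accept if all of them hold a $1$. The total cost is at most $t(c+4)$.

For $\sigma=(\sigma^1,\ldots,\sigma^t)\in(\BC^K)^t$, let $P(\sigma)$ be the acceptance probability on a random sharing of $\sigma$. Then $0\leq P\leq1$, and $P(\sigma)=0$ if some $\sigma^a$ is zero. The average of $P$ over tuples of weight-one strings is at least $16^{-t}$. Applying Lemma \ref{lem:share} to each accepting leaf gives
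\begin{equation}\label{eq:P}
P(\sigma)=\sum_\lambda a_\lambda2^{-|\lambda|}(-1)^{\lambda(\sigma)},\qquad\sum_\lambda|a_\lambda|\leq2^{t(c+4)},
\end{equation}
where $|\lambda|$ is the number of bits in the parity $\lambda$.

\textbf{A direct product bound.}
This step follows the approach of \cite{KSW,She12}. Take $\psi$ from Lemma \ref{lem:dual}, and let $\nu$ be $\psi$ minus the unit mass at $0^K$. Then $\nu$ is orthogonal to all polynomials of degree at most $d$, and $\sum|\nu|\leq4$. Let $B(\sigma)$ be the number of indices $a$ with $|\sigma^a|>1$, and define
\[
\pi(B)=\prod_{l=1}^{t/2}\Bigl(1-\frac Bl\Bigr),\qquad\Theta(\sigma)=\pi(B(\sigma))\prod_{a=1}^t\nu(\sigma^a).
\]
We have $\pi(0)=1$, and $|\pi(B)|=\binom{B-1}{t/2}\leq2^t$ for $1\leq B\leq t$. In particular, $\sum|\Theta|\leq8^t$.

The function $\pi(B(\sigma))$ is a linear combination of functions that each ignore at least $t/2$ of the strings $\sigma^a$. A parity with $|\lambda|\leq dt/2$ uses at most $d$ bits of one of those ignored strings. So $\Theta$ is orthogonal to every such parity, and \eqref{eq:P} gives
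\[
\Bigl|\sum_\sigma\Theta(\sigma)P(\sigma)\Bigr|\leq8^t\cdot2^{-dt/2}\cdot2^{t(c+4)}=2^{t(c+7-d/2)}.
\]
On the other hand, the terms with some $\sigma^a=0$ vanish, and so do the terms with $1\leq B\leq t/2$. Since $\psi_0\geq1$ and $3.3/A<2^{-14}$,
\[
\sum_\sigma\Theta(\sigma)P(\sigma)\geq\psi_0^t\Bigl(16^{-t}-2^t\sum_{B>t/2}\binom tB\Bigl(\frac{3.3}A\Bigr)^B\Bigr)\geq16^{-t}-32^{-t}\geq32^{-t}.
\]
Comparing the two bounds gives $c\geq d/2-12$.
\end{proof}

\end{document}
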